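\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bR}{\mathbf R}
\newcommand{\bn}{\mathbf n}
\newcommand{\fg}{\mathfrak g}
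\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[The Newtonian limit of the Einstein--Euler system]
{The Newtonian limit of the Einstein--Euler system, including stars with
a physical vacuum boundary and densities without compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Newtonian gaseous stars are shown to be limits of exact, asymptotically
flat solutions of the Einstein--Euler system. The stars either have a
moving surface with the physical vacuum behavior, or a density which falls
off at infinity. No symmetry or smallness is assumed, and every adiabatic
exponent $\gamma>1$ is allowed. The Newtonian motion is required to be
smooth in time and along the surface. The convergence holds on every
compact subinterval of its lifespan, with an error of order $c^{-2}$. The
class contains all Lane--Emden stars of finite mass and their non-radial
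oscillations. The proof is a Nash--Moser iteration in conormal spaces which
is uniform in the speed of light $c$ and which produces the relativistic
initial data together with the solution.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Einstein--Euler system
\begin{equation}\label{EE}
G^{\mu\nu}=\frac{8\pi}{c^4}T^{\mu\nu},\qquad (nU^\mu)_{;\mu}=0,\qquad
T^{\mu\nu}=(nc^2+ne+p)U^\mu U^\nu+pg^{\mu\nu}.
\end{equation}
Here $n$ is the rest mass density, $U$ the unit four-velocity and $e$ the
specific internal energy, and the gravitational constant equals one. As
$c\to\infty$ one formally obtains the Euler--Poisson system
\begin{equation}\label{EP}
\rho_t+\pa_i(\rho v^i)=0,\qquad
\rho(v^i_t+v^j\pa_jv^i)+\pa_ip(\rho)=-\rho\pa_i\phi,\qquad
\Delta\phi=4\pi\rho .
\end{equation}
The equation of state is
\begin{equation}\label{eos}
p=n^\gamma\,\mathsf p(n^{\gamma-1}),\qquad \gamma>1,\quad
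\mathsf p\in C^\infty[0,\infty),\quad \mathsf p(0)>0,\quad
\frac{dp}{dn}>0\ \text{ for }n>0,
\end{equation}
and $e=\int_0^np\,n^{-2}dn$. This covers the polytropes $p=Kn^\gamma$ and
Chandrasekhar's law for white dwarfs.

We ask whether a given star solving \eqref{EP} is close to a solution of
\eqref{EE} when $c$ is large. The difficulty depends on how the density
reaches zero. The static polytropes of finite mass do so in one of two ways
\cite{Ch}. For $\gamma>\frac65$ the star has a surface, and
$\rho^{\gamma-1}$ is comparable to the distance from it. This is called a
\emph{physical vacuum boundary}. For $\gamma=\frac65$ the density is
positive everywhere and decays like $|x|^{-5}$.

The Newtonian limit was established by Rendall \cite{R2} for collisionless
matter and by Oliynyk \cite{O1,O2} for fluids. Oliynyk uses the
regularization of Makino \cite{M1}, which Rendall \cite{R1} had carried
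over to \eqref{EE}. He needs $\rho^{(\gamma-1)/2}$ to be differentiable
across the boundary and of compact support. The surface is then in free
fall, so both types of static star are excluded. Brauer and Karp solved
\eqref{EE} and \eqref{EP} separately for densities which fall off at
infinity \cite{BK1,BK2}. In \cite{BK2} they raise the problem of the
Newtonian limit for such densities.

For a physical vacuum boundary, the local theory of the Euler equations is
due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}. See
\cite{GL} for \eqref{EP} and \cite{DIT} for a relativistic gas in Minkowski
space. In general relativity, stationary stars near Newtonian ones go back
to Heilig \cite{He}. Makino \cite{M2,M3} constructed spherically symmetric
motions near an equilibrium when $\frac1{\gamma-1}$ is an integer or is
large, and Disconzi and Speck have reported on the spherically symmetric
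problem \cite{DS}. Liquids, whose density jumps at the surface, are treated
in \cite{MS,HHM}, and a Newtonian limit for liquids without gravity in
\cite{MSW}. A survey is \cite{Di}. We know of no published result on the
Newtonian limit of \eqref{EE} for moving stars of either of the two types
above.

We prove the Newtonian limit for both types, without symmetry, in Theorem
\ref{thm:main}. The proof gives more: an approximate solution of \eqref{EE}
with error $O(c^{-N})$, $N>1$, lies within $O(c^{-N})$ of an exact one
(Theorem \ref{thm:shadow}).

\subsection{Structure of the proof and organization of the paper}
We correct the Newtonian solution by a Newton iteration with smoothing
\cite{Ha,SR}. The Nash--Moser method has been applied to fluids with a free
surface in \cite{Li,Tr,M2}. Three points need attention here.

First, the density and the metric are singular along the unknown surface.
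We therefore differentiate arbitrarily often only in tangential directions.
The linearized system is written in terms of the Lagrangian displacement of
the fluid \cite{FS} and the Eulerian variation of the metric, which is a
good unknown in the sense of Alinhac \cite{Al}. In these variables it has
an energy estimate which is uniform in $c$.

Second, the passage to these variables costs one normal derivative, and
tangential smoothing cannot restore it. We regain it from the equations at
every step, by changing the metric and the weight in the energy by amounts
of the size of the current error.

Third, the relativistic data have to satisfy the constraints and infinitely
many compatibility conditions at the surface, and they must not excite fast
oscillations. We never prescribe them. Each correction is switched on
during a short interval of time, which is then discarded. The switching
violates the Bianchi identity, and we compensate for this by an artificial
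stress supported in the discarded interval.

Section \ref{sec:main} contains the results and Section \ref{sec:spaces}
the properties of the function spaces. The linear theory is developed in
Section \ref{sec:tools}. In Section \ref{sec:proof} we construct one step
of the iteration and prove the theorems. The convergence of the iteration
is proved in the Appendix.

\section{Main results}\label{sec:main}

We set $\ep=1/c$ and $\alpha=1/(\gamma-1)$. The particles are labeled by
the points $y$ of an open set $\Omega\subset\R^3$ which lies on one side of
its smooth compact boundary $\Sigma$. The set $\Omega$ may be disconnected
or unbounded, and $\Omega=\R^3$ is allowed. Let $d$ be the signed distance
to $\Sigma$, positive in $\Omega$. From now on $\nabla$ and $\dv$ refer to
$y$, both $\pa_t$ and a dot denote the time derivative at fixed $y$, and
$D=(\ep\pa_t,\nabla)$.

We fix a finite family of vector fields $Z$. It consists of $\pa_t$ and of
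smooth fields on $\R^3$, constant outside a compact set, which generate the
fields tangent to $\Sigma$. In coordinates $(y^1,y^2,d)$ near $\Sigma$ the
family amounts to $\pa_t,\pa_{y^1},\pa_{y^2},d\pa_d$. Away from $\Sigma$ it
amounts to all derivatives. Products of these fields are written $Z^I$.

\begin{defn}[Conormal spaces]
On a compact time interval, $\cL^p$ is the space of functions $f(t,y)$ for
which all the norms
\[
\|f\|_{k}=\sum_{|I|\le k}\sup_t\|Z^If(t)\|_{L^p\cap L^\infty}
\]
are finite. We put $\cB=\cL^\infty$ and, with the obvious norms,
\[
\cB^1=\{f\in\cB:\nabla f\in\cB\},\qquad
\cH_\ep=\{f\in\cL^6: Df\in\cL^2\}.
\]
\end{defn}

\begin{defn}[Regular solutions]\label{def:reg}
A \emph{reference density} is a function $\rho_0\in L^1\cap L^\infty$,
positive in $\Omega$ and zero elsewhere, such that
$r_0=\rho_0^{\gamma-1}$ satisfies
\begin{equation}\label{ref}
|Z^Ir_0|\le C_Ir_0\ \text{ for all }I,\qquad
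C^{-1}d\le r_0\le Cd\ \text{ in $\Omega$ near }\Sigma .
\end{equation}
A \emph{flow} is a family $\eta(t,\cdot)$ of orientation preserving,
uniformly bi-Lipschitz maps of $\R^3$ onto itself with
$\eta-y\in\cB^1$. It defines a velocity $v=\dot\eta$ and a density
$\rho=\rho_0/J$ at the point $x=\eta(t,y)$, where $J=\det\nabla\eta$. A
\emph{regular solution} is a flow for which $(\rho,v)$ solves \eqref{EP},
with $\phi=-|x|^{-1}*\rho$.
\end{defn}

Outside $\Omega$ the flow is merely a choice of coordinates. We write
$\phi^i=-|x|^{-1}*(\rho v^i)$, and $\mathsf m$ for the Minkowski metric.

\begin{thm}[The Newtonian limit]\label{thm:main}
Assume \eqref{eos}, and let $\eta$ be a regular solution of the
Euler--Poisson system on $[t_0,T]$, where $t_0<0<T$. For all sufficiently
small $\ep>0$ the Einstein--Euler system has a solution $(g,n,U)$ on
$[0,T]\times\R^3$, in harmonic coordinates $(ct,x)$, with the following
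properties.
\begin{enumerate}
\item The fluid moves along a flow $\eta_\ep$ with the same distribution
$\rho_0\,dy$ of rest mass, and
\[
\|\eta_\ep-\eta\|_{\cB^1,k}\le C_k\ep^2\ \text{ for all }k,\qquad
\sup_{t,x}|n^{\gamma-1}-\rho^{\gamma-1}|\le C\ep^2 .
\]
\item Uniformly in $(t,x)$, and together with first derivatives,
\begin{gather*}
g_{00}=-1-2\ep^2\phi+O(\ep^4),\qquad g_{0i}=4\ep^3\phi^i+O(\ep^4),\\
g_{ij}=(1-2\ep^2\phi)\delta_{ij}+O(\ep^4).
\end{gather*}
\item The surfaces $\eta_\ep(t,\Sigma)$ form a smooth timelike
hypersurface. In the fluid near it, $n^{\gamma-1}$ is comparable to the
distance from the surface. The metric is $C^2$, and it is smooth off this
hypersurface.
\item On each time slice $g-\mathsf m\in L^6$ and $\pa g\in L^2$, and
$g-\mathsf m$ tends to zero at infinity with all its derivatives. If
$\Omega$ is unbounded and $\dot\eta\to0$ at infinity, then
$\dot\eta_\ep\to0$ at infinity.
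\end{enumerate}
\end{thm}

The second theorem supplies the Newtonian solutions.

\begin{thm}[Existence of regular solutions]\label{thm:newt}
Assume \eqref{eos} and let $\rho_0$ be a reference density.
\begin{enumerate}
\item If a flow satisfies \eqref{EP} to infinite order at $t=0$, then a
regular solution with the same Taylor series at $t=0$ exists on some
interval $[-T,T]$.
\item Suppose that $\Omega=\R^3$, or that $\alpha\in\mathbb N$ and $r_0$ is
smooth up to $\Sigma$. Then for every $v_0\in C_b^\infty(\R^3)$ there is a
regular solution near $t=0$ with initial data $(\rho_0,v_0)$.
\item Let $\eta$ be a regular solution on $[t_0,T]$ and $t_0<t_1<T$. Let
$f\in C_b^\infty$ be an external force whose support in time is a compact
subset of $(t_0,t_1)$. The linearized system with this force has a solution
$\xi\in\cB^1$ which starts from rest. For small $s$ there are regular
solutions $\eta+s\xi+O(s^2)$ of the unforced system on $[t_1,T]$.
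\end{enumerate}
\end{thm}

\subsection{Properties of the solutions}
We list three classes of bodies to which the theorems apply.

\begin{cor}[Lane--Emden stars and their oscillations]
Let $p=Kn^\gamma$ and $\gamma\ge\frac65$. On any compact time interval,
Theorem \ref{thm:main} applies to the Lane--Emden star, and to the small
nonlinear oscillations which Theorem \ref{thm:newt}\,(3) associates with an
arbitrary, not necessarily radial, force.
\end{cor}

\begin{proof}
We check \eqref{ref}. For $\gamma=\frac65$ the density is a multiple of
$(a^2+|y|^2)^{-5/2}$. For $\gamma>\frac65$ the radius is finite \cite{Ch},
and $r_0'(s)=-Cs^{-2}\int_0^s\sigma^2r_0^\alpha\,d\sigma$ with $s=|y|$.
Thus $r_0/d$ is bounded above and below near $\Sigma$. If $r_0/d$ has $k$
bounded derivatives with respect to $d\pa_d$, then so has $r_0^\alpha$.
Then $r_0'$ has $k+1$ of them, and so has its average $-r_0/d$.
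\end{proof}

The next two statements follow at once from Theorem \ref{thm:newt}\,(2).

\begin{cor}[Densities without compact support]\label{cor:tail}
Let $\gamma>1$ and $v_0\in C_b^\infty$. Let $\rho_0>0$ be integrable with
$|\nabla^k\rho_0|\le C_k\rho_0$ for all $k$. These data launch a solution
of \eqref{EP} which is the limit of solutions of \eqref{EE} in the sense of
Theorem \ref{thm:main}.
\end{cor}

\begin{cor}[Several stars of arbitrary shape]
Let $\gamma\in\{2,\frac32,\frac43,\dots\}$ and $v_0\in C_b^\infty$. Let
$\Omega$ be bounded, and let $\rho_0^{\gamma-1}\in C^\infty(\overline\Omega)$
be positive in $\Omega$ and vanish on $\Sigma$ with nonzero gradient. Then
the conclusion of Corollary \ref{cor:tail} holds.
\end{cor}

\subsection{The scope of the conormal setting}
\begin{itemize}
\item The spaces ask for only one normal derivative. They admit the term
$d^{\alpha+2}$ which occurs in $r_0$ for a Lane--Emden star, and for this
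reason Theorem \ref{thm:main} needs no restriction on $\gamma$.
\item If $\Sigma\ne\emptyset$ and $\alpha\notin\mathbb N$, regularity
imposes compatibility conditions on the Newtonian data, namely those of
Theorem \ref{thm:newt}\,(1). We do not claim that they hold for arbitrary
data.
\item The relativistic data are constructed, and we make no assertion about
other data with the same limit.
\item Corollary \ref{cor:tail} answers the question of \cite{BK2} for
densities with, for instance, power law or exponential decay. It does not
cover densities with zeros of Makino's type. When these have compact
support they are the subject of \cite{O1,O2}.
\end{itemize}

\section{Conormal spaces}\label{sec:spaces}

\subsection{Properties of the conormal spaces}
All constants in this section are independent of $\ep\in[0,1]$. They are
uniform for time intervals whose lengths are bounded above and below.

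\begin{prop}[Interpolation and multiplication]\label{prop:interp}
In each of the spaces above, $\|f\|_j\le C\|f\|_0^{1-j/k}\|f\|_k^{j/k}$ for
$j\le k$. The products $\cB\cdot\cL^p\subset\cL^p$,
$\cL^2\cdot\cL^2\subset\cL^1$ and $\cB^1\cdot\cB^1\subset\cB^1$ satisfy
\[
\|fg\|_k\le C_k(\|f\|_k\|g\|_0+\|f\|_0\|g\|_k).
\]
If $\Phi$ is smooth and $\|f\|_0$ is bounded, then
$\|\Phi(f)\|_k\le C_k(1+\|f\|_k)$ in $\cB$ and in $\cB^1$. Finally
$r_0\cB\subset\cB^1$ and $\rho_0\cB\subset\cL^1$.
\end{prop}

\begin{proof}
Taylor's formula along the flow of $Z$ gives
$\|Zf\|_0^2\le C\|f\|_0\|f\|_2$. Hence
$\|f\|_k^2\le C\|f\|_{k-1}\|f\|_{k+1}$, and the first claim follows. The
next two follow from it by the Leibniz and chain rules. The last one
follows from \eqref{ref}, because $r_0\nabla$ is a combination of the
fields $Z$ with coefficients in $\cB$.
\end{proof}

We call $f$ \emph{$L^2$-conormal} if all $Z^If$ belong to
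$L^\infty_tL^2_y$. For a vector field $F$ near $\Sigma$ we write
$F^\perp=F\cdot\nabla d$.

\begin{prop}[Sobolev embedding]\label{prop:emb}
Let $f$ be $L^2$-conormal. The following hold with the loss of a fixed
number of derivatives.
\begin{enumerate}
\item $f\in\cB$ away from $\Sigma$, and $f\in|d|^{-1/2}\cB$ near $\Sigma$.
\item If $\pa_df$ is $L^2$-conormal in a neighborhood of $\Sigma$, then
$f\in\cB$ near $\Sigma$. In particular $F^\perp\in\cB$ if $F$ and $\dv F$
are $L^2$-conormal.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) use the Sobolev inequality, near $\Sigma$ in the variables
$(y^1,y^2,\log|d|)$. For (2) use it in $d$ and then in $(y^1,y^2)$, and
note that $\pa_d\,d\pa_d=(1+d\pa_d)\pa_d$. The difference
$\pa_dF^\perp-\dv F$ contains only tangential derivatives of $F$.
\end{proof}

\begin{prop}[Smoothing]\label{prop:smooth}
For any $l$ and all large $\theta$ there are operators $S_\theta$, taking
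functions on $[s,T]$ to functions on $[s+\theta^{-1},T]$, such that in
$\cB^1$ and in $\cH_\ep$
\[
\|S_\theta f\|_{k+j}\le C_{k,j}\theta^j\|f\|_k,\qquad
\|f-S_\theta f\|_k\le C_k\theta^{-l}\|f\|_{k+l}\qquad(j,k\ge0).
\]
\end{prop}

\begin{proof}
Take a finite partition of unity in $y$, one member of which equals one
near infinity. Let $\varphi\in C_c^\infty((0,1)^4)$ have integral one and
vanishing moments of orders $1,\dots,l$. Replace a piece of $f$ supported
in a chart at $\Sigma$ by
\[
\int\varphi(\sigma)\,f\bigl(t-\tfrac{\sigma_0}\theta,\,
y^1-\tfrac{\sigma_1}\theta,\,y^2-\tfrac{\sigma_2}\theta,\,
e^{-\sigma_3/\theta}d\bigr)\,d\sigma .
\]
For the remaining piece use translations in all four variables. In each
case we average over an abelian group which acts boundedly on the space and
whose generators are equivalent to the fields $Z$. Integration by parts in
$\sigma$ gives the first inequality, and Taylor's formula the second.
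\end{proof}

\subsection{Estimates in the normal direction}
The next lemma is applied in $\Omega$ near $\Sigma$.

\begin{lem}\label{lem:hardy}
\hfill
\begin{enumerate}
\item If $f\in d^{\mu}\cB$ and $\mu>-1$, then $\int_0^df\in d^{\mu+1}\cB$.
\item If $\pa_dq\in d^{-\mu}\cB$ with $0\le\mu\ne1$, and $q\in\cB$ away
from $\Sigma$, then $q\in d^{-\max(\mu-1,0)}\cB$.
\item Let $z\in d^{-\mu}\cB$ and $\mu-1\le\mu'<\alpha$. Suppose that the
divergence of $\rho_0z$, extended by zero across $\Sigma$, is a function in
$d^{\alpha-1-\mu'}\cB$. Then $z^\perp\in d^{-\mu'}\cB$.
\end{enumerate}
\end{lem}

\begin{proof}
The bounds in (1) and (2) follow by integration. Tangential derivatives
commute with the integral, and $d\pa_d$ removes it. In (3) we have
$\pa_d(\rho_0z^\perp)\in d^{\alpha-1-\mu'}\cB$ across $\Sigma$, while
$\rho_0z^\perp=0$ for $d<0$. So (1) applies.
\end{proof}

\section{Mathematical tools}\label{sec:tools}

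\subsection{The equations in Lagrangian variables}
Put $x^0=t/\ep$ and
\[
\fg^{\mu\nu}=\sqrt{-g}\,g^{\mu\nu}=\mathsf m^{\mu\nu}+\ep^2u^{\mu\nu}.
\]
A \emph{state} is a pair $X=(\eta,u)$ of a flow and a symmetric matrix
$u\in\cH_\ep$. Differences of states lie in $\cX=\cB^1\times\cH_\ep$. We
identify functions of $(t,x)$ and of $(t,y)$ through $x=\eta(t,y)$. The
symbol $\pa_\mu$ always means $\pa/\pa x^\mu$, so that
$\pa_0=\ep(\pa_t-v^i\pa_i)$. Piola's identity reads
\begin{equation}\label{piola}
J\pa_\mu F^\mu=\ep\pa_t(JF^0)+
\nabla_a\Bigl(J\frac{\pa y^a}{\pa x^i}(F^i-\ep v^iF^0)\Bigr).
\end{equation}
We write $\Box=\pa_\mu\fg^{\mu\nu}\pa_\nu$. Then
$J\Box=D_\mu\mathsf G^{\mu\nu}D_\nu$ with a symmetric matrix
$\mathsf G\in\cB$. For small $\ep$, both $-\mathsf G^{00}$ and
$(\mathsf G^{ab})$ are uniformly positive.

\subsubsection*{The fluid}
Given a state, let $\rho=\rho_0/J$, $r=\rho^{\gamma-1}\in r_0\cB$,
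$V=(1,\ep v)$ and $\beta=\sqrt{-g(V,V)}$. We define $U=V/\beta$ and
$n=\rho\beta/\sqrt{-g}$, so that rest mass is conserved identically. The
Lagrangian per unit mass, $\ell=\ep^{-2}(1-\beta)-\beta e(n)$, is a smooth
function of $(r,v,u,\ep)$ up to $r=0$ and $\ep=0$. Expanding $g$ gives
\begin{equation}\label{ell}
\ell=\tfrac12|v|^2-\alpha\int_0^r\mathsf p-\tfrac14(u^{00}+u^{ii})
+\ep u^{0i}v^i+O(\ep^2).
\end{equation}
Let $P=\ell_v$ and $\Lambda=\ell+r\ell_r/\alpha$. Both belong to $\cB^1$.
By \eqref{eos} and \eqref{ell}, $\ell_{vv}$ and $-\Lambda_r$ are uniformly
positive for small $\ep$, and $\ell_{vu}=O(\ep)$. On $\Omega$ we define the
one-form
\begin{equation}\label{euler}
\cE=\pa_t(P_i\nabla\eta^i)-\nabla\Lambda .
\end{equation}
Its components with respect to $dx^i$ are
\begin{equation}\label{euler2}
\cE_i=\dot P_i-\tfrac r\alpha\ell_{rv}\,\pa_iv-\Lambda_r\pa_ir
-\Lambda_u\pa_iu .
\end{equation}
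To identify $\cE$, let $\mathsf h=\ep^{-2}+e+p/n$. Differentiating $\ell$
gives $P_i=\ep\mathsf hU_i$ and $\Lambda=\ep^{-2}-\mathsf h\beta$. Since
$\mathrm dp=n\,\mathrm d\mathsf h$ and rest mass is conserved,
\[
\sqrt{-g}\,T^\mu{}_{\nu;\mu}\,\mathrm dx^\nu
=\rho\,i_V\mathrm d(\mathsf hU_\nu\,\mathrm dx^\nu).
\]
The form $i_V\mathrm d(\mathsf hU_\nu\,\mathrm dx^\nu)$ annihilates
$V=\ep\pa_t$, and by Cartan's formula its restriction to a time slice is
$\cE$. Thus $\cE=0$ is the relativistic Euler equation.

\subsubsection*{The field}
Let $\cT=16\pi\ep^2(-g)T$. Then $\cT=\rho\,\Theta(r,v,u,\ep)$ with a smooth
function $\Theta=16\pi V\otimes V+O(\ep^2)$. Einstein's equations are
$\cG=0$, where $\cG=2\ep^{-2}(-g)G-\cT$. We put
\[
H^\nu=\pa_\mu u^{\mu\nu},\qquad
(\cS H)^{\mu\nu}=\pa_\lambda\bigl(\fg^{\mu\lambda}H^\nu
+\fg^{\nu\lambda}H^\mu-\fg^{\mu\nu}H^\lambda\bigr).
\]
By \cite[\S96]{LL}, $2(-g)G^{\mu\nu}$ differs from
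$\pa_\kappa\pa_\lambda(\fg^{\mu\nu}\fg^{\kappa\lambda}
-\fg^{\mu\kappa}\fg^{\nu\lambda})$ by a quadratic form in $\pa\fg$. Hence
\begin{equation}\label{red}
\cR:=\cG+\cS H=\Box u+\ep^2Q-\cT .
\end{equation}
Here and below $Q$ is a quadratic form in $\pa u$ whose coefficients are
smooth functions of $\fg$. In the constraints $\cC^\nu:=\cG^{0\nu}$, the
derivative $\pa_0$ acts on the expression
$\fg^{0i}\pa_iu^{0\nu}-\fg^{00}\pa_iu^{i\nu}$. Exchanging $\pa_0$ and
$\pa_i$ there, we find
\begin{equation}\label{con}
\cC^\nu=\pa_i\bigl(a^{i\nu}(\fg)\,\pa u\bigr)+\ep^2Q-\cT^{0\nu}
\end{equation}
with smooth $a^{i\nu}$. When $\fg$ is replaced by $\mathsf m$, the first
term is $\Delta u^{00}-\pa_i\pa_ju^{ij}$ for $\nu=0$, and
$\Delta u^{0j}+\pa_0\pa_iu^{ij}-\pa_jH^0$ for $\nu=j$.

For a symmetric matrix $S$ let
\[
(\Div S)^\nu=(-g)\bigl((-g)^{-1}S^{\mu\nu}\bigr)_{;\mu}
=\pa_\mu S^{\mu\nu}+\ep^2\Gamma^\nu_{\kappa\lambda}S^{\kappa\lambda}.
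\]
The array $\Gamma$ is linear in $\pa u$, with coefficients smooth in $\fg$.
If $\pa^2u$ is bounded, the Bianchi identity holds in distributions, by
mollification. Since $\cT\in W^{1,1}_{\rm loc}$, it gives
\begin{equation}\label{bianchi}
\Div\cG=\rho\,\mathsf N\cE,
\end{equation}
where the matrix $\mathsf N$ is smooth in $(\nabla\eta,v,u,\ep)$. We also
need the operator
\begin{equation}\label{W}
\cW H:=\Div\cS H=\pa_\mu\pa_\lambda(\fg^{\mu\lambda}H)+\ep^2\Gamma\,\cS H .
\end{equation}

The formulas \eqref{euler}--\eqref{con} make sense for $\ep=0$. In that
case we admit only states with $u^{i\nu}=0$. Then $H=0$ and
$\cC^\nu=\cR^{0\nu}$, and $\cE=\cR=0$ is the system \eqref{EP} with
$u^{00}=4\phi$.

\subsection{Convention about constants}
Fix a state $X_0$. It may depend on $\ep$, but its norms and its
bi-Lipschitz constant are bounded independently of $\ep$. We consider small
$\ep\ge0$ and states with $\|X-X_0\|_m$ small, and we put
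$A_k=1+\|X-X_0\|_k$. The integer $m$ will be increased finitely many times.
It never depends on $k$, and \emph{no constant depends on $\ep$}.

A \emph{coefficient} in one of our spaces is a function $a$ with
$\|a\|_k\le C_kA_{k+m}$ for all $k$. The symbol $\cB\cdot f$ stands for a
linear expression in $f$ with coefficients in $\cB$, and similarly for the
other spaces. We write $g\prec f$ if
\begin{equation}\label{tame}
\|g\|_k\le C_k\tau^{-C_k}\bigl(\|f\|_{k+m}+A_{k+m}\|f\|_m\bigr)
\quad\text{for all }k .
\end{equation}
Here $\tau\le1$ is the length of the cutoff intervals of Section
\ref{sec:proof}. Until then $\tau=1$. The relation $\prec$ is transitive.
By Section \ref{sec:spaces} it is preserved by the fields $Z$, by
multiplication with coefficients, by integration in time, and by the
operations of Proposition \ref{prop:emb} and Lemma \ref{lem:hardy}. In the
linear problems below, a statement that an unknown belongs to a space
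includes the bound $\prec$ by the data. A function \emph{vanishes in the
past} if it vanishes to infinite order at the left end of the time
interval.

\subsection{The elliptic estimate}
\begin{lem}\label{lem:ell}
Let $a$ be a uniformly positive matrix of coefficients in $\cB$. Let
$b_1,b_2$ be coefficients in $\cL^2$ which are small in $L^\infty_tL^3$,
and let $0\le\lambda\le1$. For $F_0,F_1\in\cL^2$ and $F_2\in\cL^1$, the
system
\[
\dv(a\nabla\psi+b_1\psi)+b_2\nabla\psi-\lambda^2\psi
=\lambda F_0+\dv F_1+F_2
\]
has a unique solution $\psi\in\cH_0$ with $\lambda\psi\in\cL^2$. Both are
$\prec(F_0,F_1,F_2)$, uniformly in $\lambda$.
\end{lem}

\begin{proof}
For each $t$ we apply the Lax--Milgram lemma with the norm
$\|(\lambda\psi,\nabla\psi)\|_{L^2}$, using
$\|\psi\|_{L^6}\le C\|\nabla\psi\|_{L^2}$ and $F_2\in L^{6/5}$.

Regard the equation as one between densities. The Lie derivative along $Z$
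commutes with $\nabla$ and $\dv$. So $Z\psi$ solves the same system, with
additional sources of the same type in which the coefficients are
differentiated. This is justified by difference quotients along the flow of
$Z$. Let $E_k$ be the $L^2$-conormal norm of order $k$ of
$(\lambda\psi,\nabla\psi)$. We obtain
$E_k\le C_k(\|F\|_k+\sum_{j<k}A_{k-j+m}E_j)$. By interpolation the sum is
at most $C_k(E_{k-1}+A_{k+m}E_0)$, and induction gives \eqref{tame} for
$E_k$.

By Proposition \ref{prop:emb}, $\psi$ and
$(a\nabla\psi+b_1\psi-F_1)^\perp$ belong to $\cB$. Hence the tangential
derivatives of $\psi$ belong to $\cB$, and then so does $\pa_d\psi$.
\end{proof}

We define
\[
\cY_\ep=\dv\cL^2+\ep\cL^2,\qquad
\|F\|_{\cY_\ep,k}=\|(\ep\psi,\nabla\psi)\|_{\cL^2,k}
\quad\text{where }(\Delta_y-\ep^2)\psi=F.
\]
By the lemma, any representation of $F$ bounds these norms with a fixed
loss of derivatives, and $\cL^1\subset\cY_0\subset\cY_\ep$. An expression
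$F$ written in the variables $x$ is said to belong to $\cY_\ep$ if $JF$
does. By \eqref{piola} and the Leibniz rule,
\begin{equation}\label{Yrules}
\pa_i\cL^2=\cY_0,\qquad \pa_\mu\cL^2\subset\cY_\ep,\qquad
a\,\cY_0\subset\cY_0\quad\text{if }a\in\cB,\ \nabla a\in\cL^2 .
\end{equation}

Let $\cF$ be the space of one-forms $f\in\cB$ on $\Omega$ such that
$f\cdot Z\in\cB^1$ for the spatial fields $Z$. It contains
$\cB^1\nabla\cB^1$ and $r_0\cB$. The \emph{residual} of a state is
\[
\bR(X)=(\cE,\,J\cR,\,H,\,J\cC)\in\cF\times\cY_\ep\times\cL^2\times\cY_0 .
\]
Proposition \ref{prop:interp}, applied to \eqref{euler}, \eqref{red} and
\eqref{con} in the form \eqref{piola}, gives
\begin{equation}\label{taylor}
\mathrm d\bR(X)Y\prec Y,\qquad
\bR(X+Y)-\bR(X)-\mathrm d\bR(X)Y\prec\|Y\|_m\,Y,
\end{equation}
the latter for $\|Y\|_m$ small.

\begin{lem}[Second derivatives]\label{lem:second}
If $f\in\cH_\ep$ and $\Box f\in\cL^2$, then $\pa^2f\in\cL^2$ and
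$\pa^2f\prec(f,\Box f)$. If in addition $\fg^{\mu\nu}\pa_\mu\pa_\nu f$ is
continuous, then so is $\pa^2f$.
\end{lem}

\begin{proof}
Only a neighborhood of $\Sigma$ matters. Let $\bn$ be the unit vector in
the direction of $(\pa_id)$. It is parallel to
$\pa_{y^1}\eta\times\pa_{y^2}\eta$, and therefore $\bn\in\cB^1$. Consider
$\pa^2f$ in the frame $V,\pa_{y^1}\eta,\pa_{y^2}\eta,\bn$. All its
components except $\pa^2f(\bn,\bn)$ are given by tangential derivatives of
$\pa f$. The remaining one occurs in
$\fg^{\mu\nu}\pa_\mu\pa_\nu f\in\cL^2$ with the factor $1+O(\ep^2)$. So
$\pa^2f\in\cB$ on both sides of $\Sigma$. The gradient $\pa f$ has no jump,
because $f$ is continuous and $\Box f$ is a function. Thus
$\pa f\in\cB^1$, and its tangential derivatives are continuous. This gives
the last claim.
\end{proof}

\subsection{Energy estimates}
For a vector field $z$ on $\Omega$ let $\cD z=\rho_0^{-1}\dv(\rho_0z)$. The
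linearized equations will take the form
\begin{align}
\pa_t(\mathsf M\dot z+r_0\mathsf b\,\cD z)
+\nabla\bigl(r_0(\mathsf b\cdot\dot z-\mathsf a\,\cD z+\cB\cdot z)\bigr)
&=\cB\cdot(z,\dot z,r_0\cD z,h,Dh)+f,\label{L1}\\
D_\mu(\mathsf G^{\mu\nu}D_\nu h)+\dv(\rho_0\cB\cdot z)
&=\ep\rho_0\cB\cdot(z,\dot z)+\ep\cL^2\cdot(h,Dh)+F.\label{L2}
\end{align}
The first equation holds in $\Omega$ and the second in $\R^3$. Here
$\mathsf M,\mathsf a,\mathsf b$ are coefficients in $\cB$, the matrix
$\mathsf M$ is symmetric, and $\mathsf M,\mathsf a$ are uniformly positive.

\begin{lem}\label{lem:energy}
Let $f\in\cB$ and $F\in\cY_\ep$ vanish in the past. Then
\eqref{L1}--\eqref{L2} has a solution which vanishes in the past and has
the following properties, with bounds $\prec(f,F)$.
\begin{enumerate}
\item $\sqrt{\rho_0}\,z$, $\sqrt{\rho_0r_0}\,\cD z$ and $Dh$ are
$L^2$-conormal, and $h\in\cL^6$. After extension by zero,
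$\dv(\rho_0z)=\rho_0\cD z$ holds across $\Sigma$.
\item $Dh\in\cB+\rho_0\cB\cdot z$.
\item $z\in\cB$ away from $\Sigma$, and $z\to0$ at infinity if $f$ does.
\end{enumerate}
Equation \eqref{L2} alone, with $z=0$, has a unique solution $h\in\cH_\ep$
which vanishes in the past, and $h\prec F$.
\end{lem}

\begin{proof}
\emph{The basic estimate.} We look for $z(t)$ in the closure of
$C_c^\infty(\Omega)$ under the norm
$\|\sqrt{\rho_0}(z,\sqrt{r_0}\,\cD z)\|_{L^2}$. Since $\rho_0/r_0$ is
locally integrable, this implies the last assertion of (1). Let $E_k(t)$ be
the sum over $|I|\le k$ of the $L^2$ norms of
\[
Z^I\bigl(\sqrt{\rho_0}\,z,\ \sqrt{\rho_0}\,\dot z,\
\sqrt{\rho_0r_0}\,\cD z,\ Dh\bigr).
\]
We allow the more general sources
$f=\dot K_1+\nabla(\sqrt{r_0}K_2)+K_3$ and $F=D_\mu K_4^\mu+\ep K_5$, where
the $K_j$ vanish in the past.

Multiply \eqref{L1} by $\rho_0\dot z$ and \eqref{L2} by $-\dot h$, and
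integrate. The two terms
$\pm\int\rho_0r_0(\mathsf b\cdot\dot z)\cD\dot z$ cancel, and so do
$\pm\ep\int\mathsf G^{0a}\dot h\nabla_a\dot h$. Up to $O(E_0^2)$ the
principal terms give
\[
\frac12\frac d{dt}\int\Bigl(\rho_0\,\mathsf M\dot z\cdot\dot z
+\rho_0r_0\,\mathsf a\,(\cD z)^2-\mathsf G^{00}|\ep\dot h|^2
+\mathsf G^{ab}\nabla_ah\cdot\nabla_bh\Bigr)dy .
\]
The terms $\nabla(\sqrt{r_0}K_2)$ and $\nabla_aK_4^a$ are integrated by
parts in $y$ and then in $t$. The boundary terms in time are estimated by
$\|K(t)\|\le\int^t\|\dot K\|$. We treat $\nabla(r_0\cB\cdot z)$ and
$\dv(\rho_0\cB\cdot z)$ in the same way. Every other term of \eqref{L2} has
a factor $\ep$, which turns $\dot h$ into $D_0h$. An undifferentiated $h$
is always multiplied by a function in $L^3$. So Gronwall's inequality gives
\begin{equation}\label{basic}
E_0(t)\le C\int^t\Bigl(\|\sqrt{\rho_0}(\dot K_1,\dot K_2,K_3)\|_{L^2}
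+\|(\dot K_4,K_5)\|_{L^2}\Bigr).
\end{equation}

\emph{Higher derivatives.} Regard \eqref{L1} as an equation between
one-forms, \eqref{L2} as one between densities, and $\rho_0z$ as a vector
density. Lie derivatives along $Z$ commute with $\pa_t$, $\nabla$ and
$\dv$, and by \eqref{ref} they preserve the weights. So the Lie derivatives
of order $k$ solve the same system with additional sources $K_1,\dots,K_5$.
These are sums over $j<k$ of quantities controlled by $E_j$, multiplied by
at most $k-j$ derivatives of a coefficient. Since $\pa_t$ is one of the
fields $Z$, \eqref{basic} gives
\begin{equation}\label{higher}
E_k(t)\le C_k\int^t\Bigl(E_k+\sum_{j<k}A_{k-j+m}E_j
+\sum_{|I|\le k}\|\sqrt{\rho_0}Z^If\|_{L^2}\Bigr)+C_k\|F\|_{k+1}.
\end{equation}
Gronwall's inequality, followed by interpolation and induction as in Lemma
\ref{lem:ell}, gives \eqref{tame} for $\sup_tE_k$. Here we use
$\rho_0\in L^1$.

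\emph{Existence.} For $\ep>0$ we use Galerkin's method with a time
independent basis. The approximations satisfy the estimates above for pure
time derivatives. So we obtain a solution all of whose time derivatives
have finite energy, and by \eqref{basic} it is unique in this class. We now
use induction on the number of spatial fields $Z$, allowing any number of
time derivatives. Difference quotients along the flow of a further field
solve the system with sources $K_j$. These sources and their time
derivatives are bounded by the induction hypothesis. Hence all $E_k$ are
finite. For $\ep=0$ we keep the coefficients fixed, insert a positive $\ep$
in $D$, and pass to the weak limit.

\emph{Pointwise bounds.} Proposition \ref{prop:emb} gives $h\in\cL^6$, and
$Dh\in\cB$ away from $\Sigma$. Write $F=\dv F_1+\ep F_0$. By \eqref{L2} the
field $\mathsf G^{a\nu}D_\nu h+\rho_0\cB\cdot z-F_1^a$ has an
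$L^2$-conormal divergence. So its normal component is in $\cB$, and solving
for $\pa_dh$ proves (2).

On compact subsets of $\Omega$, (3) follows from (1). Let $y_0\in\Omega$
be large. By \eqref{ref} there is $N$ such that
$\rho_0(y)\le Ce^{N|y-y_0|}\rho_0(y_0)$ for all $y$. Put
$\varpi=\exp(-N\sqrt{1+|y-y_0|^2})$. Then $\varpi z$ solves an equation of
the form \eqref{L1} without $h$, with coefficients bounded independently of
$y_0$ and with the source $\varpi(f+\cB\cdot(h,Dh))$. We apply
\eqref{higher} to this equation alone, divide by $\sqrt{\rho_0(y_0)}$, and
use the Sobolev inequality on the unit ball at $y_0$. This bounds
$Z^Iz(y_0)$, in the form \eqref{tame}, by the $L^2$ norms of
$e^{-N|y-y_0|/2}Z^{I'}(f,h,Dh)$. Both parts of (3) follow.
\end{proof}

\subsection{The linearized system}
We call a state \emph{improved} if $\Box u$ is a coefficient in $\cL^1$.
By Lemma \ref{lem:second}, $\pa^2u$ is then a coefficient in $\cL^2$. For
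the rest of this section $X$ is improved and $\|\cE\|_m$ is small.

The gradient of $r$ is only bounded. The next lemma replaces $r$ by a
function with a Lipschitz gradient, at the cost of an error of the size of
$\cE$.

\begin{lem}\label{lem:weight}
We have $\cE_i=\pa_i\zeta+\cE_i^*$, where $\zeta/r_0\in\cB$ and
$\cE^*\in\cB^1$ are both $\prec\cE$. For $\tilde r=r+\zeta/\Lambda_r$, the
functions $\tilde r/r_0$ and $r_0/\tilde r$ are coefficients in $\cB$, and
$\pa_i\tilde r$ is a coefficient in $\cB^1$ on $\Omega$.
\end{lem}

\begin{proof}
Near $\Sigma$ write $\cE_i=\cE_i^\top+\mathfrak e\,\pa_id$ with
$\cE^\top\perp\bn$ and $\mathfrak e\in\cB$. The vector $\cE^\top$ is
determined by its products with $\pa_{y^1}\eta$ and $\pa_{y^2}\eta$. These
are in $\cB^1$ because $\cE\in\cF$, and hence $\cE^\top\in\cB^1$. Let
$\zeta$ be $\int_0^d\mathfrak e$, cut off away from $\Sigma$. Then $\zeta$
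and $\pa_i\zeta-\mathfrak e\,\pa_id$ lie in $d\cB\subset\cB^1$. This proves
the decomposition. As $\cE$ is small, $\tilde r/r$ is close to one. By
\eqref{euler2},
\[
\Lambda_r\pa_i\tilde r=\dot P_i-\tfrac r\alpha\ell_{rv}\pa_iv
-\Lambda_u\pa_iu-\cE^*_i-\zeta\,\pa_i\Lambda_r/\Lambda_r ,
\]
and every term on the right is in $\cB^1$.
\end{proof}

For an increment $Y=(\xi,w)$ and a quantity $q$ depending on the state, let
\[
\delta q=\frac d{ds}q(X+sY)\Big|_{s=0},\qquad q'=\delta q-\xi^i\pa_iq
\]
be its Lagrangian and Eulerian variations. We put $h=u'=w-\xi^i\pa_iu$, and
we assume $\xi,h\in\cB^1$. Then $(\pa u)'=\pa h$ and
$\rho'=-\pa_i(\rho\xi^i)$. For a divergence we define
$(\pa_\mu F^\mu)'=\pa_\mu F'^\mu$. With $\xi^0=0$ and
$F\in W^{1,1}_{\rm loc}$, differentiating \eqref{piola} gives
\[
J^{-1}\delta(J\pa_\mu F^\mu)
=\pa_\mu\bigl(\delta F^\mu+F^\mu\pa_i\xi^i-F^\nu\pa_\nu\xi^\mu\bigr)
=\pa_\mu F'^\mu+\pa_i(\xi^i\pa_\mu F^\mu).
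\]
Therefore
\begin{equation}\label{lagr}
J^{-1}\delta(Jq)=q'+\pa_i(\xi^iq)\qquad\text{for }q=\cR,\ \cG,\ \Div\cT .
\end{equation}
Let $\one$ denote the matrix $\operatorname{diag}(0,1,1,1)$.

\begin{prop}\label{prop:lin}
Let $f\in\cF$, $F\in\cY_\ep$ and $\psi\in\cH_0$ vanish in the past, and put
$\psi_1=-\int^t\psi/\fg^{00}\,dt\in\cH_0$. There are $\xi\in\cB^1$ and
$h\in\psi_1\one+\cH_\ep$, vanishing in the past and $\prec(f,F,\psi)$, such
that
\[
\cR'=F-\ep\,\pa_0\psi\,\one ,
\]
and such that, in $\cF$,
\[
\delta\cE-f\prec\bigl(\|\cE\|_m\,\xi,\ \|\xi\|_m\,\cE\bigr).
\]
If $f\to0$ at infinity, then so does $\xi$.
\end{prop}

\begin{proof}
\emph{Step 1: the fluid equation.} From \eqref{euler} we get
$\delta\cE=\dot\omega_0+\nabla q_0$, where
\[
\omega_0=\delta P_i\nabla\eta^i-\xi^i\nabla P_i,\qquad
q_0=\pa_t(P\cdot\xi)-\delta\Lambda .
\]
Here $\delta P=\ell_{vv}\dot\xi+\ell_{vr}\delta r+\ell_{vu}w$ and
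$\delta r=-\frac r\alpha\pa_i\xi^i$. Since
$\Lambda_v=P+\frac r\alpha\ell_{rv}$, formula \eqref{euler2} gives
\[
q_0=\cE_i\xi^i-\Lambda_r(\delta r-\xi^i\pa_ir)
-\tfrac r\alpha\ell_{rv}v'-\Lambda_uh,\qquad v'=\dot\xi-\xi^i\pa_iv .
\]
We now pass from $r$ to $\tilde r$ and set
\begin{gather}
\vartheta=-\tfrac{\tilde r}\alpha\pa_i\xi^i,\qquad
\sigma=\vartheta-\xi^i\pa_i\tilde r
=-\tfrac1\alpha\tilde r^{1-\alpha}\pa_i(\tilde r^\alpha\xi^i),
\label{sigma}\\
\omega=(\ell_{vv}\dot\xi+\ell_{vr}\vartheta+\ell_{vu}w)_i\nabla\eta^i
-\xi^i\nabla P_i,\qquad
q=-\Lambda_r\sigma-\tfrac{\tilde r}\alpha\ell_{rv}v'-\Lambda_uh .
\label{omega}
\end{gather}
By Lemma \ref{lem:weight},
\[
\omega_0-\omega=\zeta\,\cB\cdot\nabla\xi\in r_0\cB,\qquad
q_0-q=\cE_i^*\xi^i+\zeta\,\cB\cdot(\xi,\dot\xi,\nabla\xi)\in\cB^1 .
\]
So the claim on $\delta\cE$ follows once we find $\xi\in\cB^1$ with
\begin{equation}\label{lin}
\dot\omega+\nabla q=f .
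\end{equation}
Substitute $\xi=\Upsilon z^a\nabla_a\eta$, where
$\Upsilon=(r/\tilde r)^\alpha$. Since $J\tilde r^\alpha\Upsilon=\rho_0$, we
have $\sigma=-\frac1\alpha\tilde r\Upsilon\,\cD z$. Then \eqref{lin} has
the form \eqref{L1}, with
\[
\mathsf M_{ab}=\Upsilon\ell_{vv}(\nabla_a\eta,\nabla_b\eta),\qquad
r_0\mathsf b_a=-\tfrac1\alpha\tilde r\Upsilon\,\ell_{rv}\nabla_a\eta,\qquad
r_0\mathsf a=-\tfrac1\alpha\tilde r\Upsilon\Lambda_r .
\]
The derivative $\dot h$ occurs only with the factor $\ell_{vu}=O(\ep)$.

\emph{Step 2: the field equation.} Let $\Theta_*=\Theta+r\Theta_r/\alpha$.
Both $\Theta$ and $\Theta_*$ are constant up to $O(\ep)$. Hence
\begin{gather*}
\cT'=\rho'\Theta_*+\rho(\Theta_vv'+\Theta_uh)
=-\pa_i(\rho\Theta_*\xi^i)+\ep\rho\,\cB\cdot(\xi,\dot\xi,h),\\
\cR'=\Box h+\ep^2\cL^2\cdot(h,\pa h)-\cT' .
\end{gather*}
By the definition of $\psi_1$ we have
$\fg^{\mu\nu}\pa_\nu\psi_1+\ep\psi\,\fg^{\mu0}/\fg^{00}\in\cL^2$. Since
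$\pa_i(\psi\,\fg^{i0}/\fg^{00})\in\cL^2$, it follows that
$\Box\psi_1+\ep\pa_0\psi\in\cY_\ep$. Moreover $\psi_1,D\psi_1\in\cB$. So
the equations for $(z,h-\psi_1\one)$ have the form
\eqref{L1}--\eqref{L2}, with sources in $\cB\times\cY_\ep$. We solve them
by Lemma \ref{lem:energy}. It remains to examine the solution near
$\Sigma$.

\emph{Step 3: $\xi$ is bounded.} By Proposition \ref{prop:emb}\,(1),
$\xi\in d^{-\mu}\cB$ for a non-integer
$\mu\in[\frac{\alpha+1}2,\alpha+1)$. We show that then
$\xi\in d^{-\mu'}\cB$, where $\mu'=\max(\mu-1,0)<\alpha$.

The quantities $\vartheta$ and $\omega$ lie in $d^{-\mu}\cB$. By
\eqref{lin} and Lemma \ref{lem:hardy}\,(2), $q\in d^{-\mu'}\cB$. By
\eqref{omega} the same holds for $\sigma$, so that
$\dv(\rho_0z)\in d^{\alpha-1-\mu'}\cB$. Lemma \ref{lem:hardy}\,(3) gives
$z^\perp\in d^{-\mu'}\cB$, that is, $\bn\cdot\xi\in d^{-\mu'}\cB$. The
tangential derivatives of $\tilde r$ lie in $d\cB$. Hence
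$\xi^i\pa_i\tilde r$ and $\vartheta$ lie in $d^{-\mu'}\cB$. Integrating the
tangential components of \eqref{lin} in time, we find that
$\omega_1,\omega_2$ lie there too. Now
\begin{equation}\label{ode}
\ell_{vv}(\dot\xi,\pa_{y^a}\eta)=\omega_a+\cB^1\cdot(\xi,\vartheta,h)
\quad(a=1,2),\qquad
\bn\cdot\dot\xi=\pa_t(\bn\cdot\xi)-\dot\bn\cdot\xi .
\end{equation}
The coefficients are in $\cB^1$ because $\pa u$ and the tangential
derivatives of $P$ are. Since $\ell_{vv}$ is positive, \eqref{ode} can be
solved for $\dot\xi$. It is a linear ordinary differential equation with a
source in $d^{-\mu'}\cB$, and so $\xi\in d^{-\mu'}\cB$.

After finitely many repetitions $\xi\in\cB$. Lemma \ref{lem:energy}\,(2)
then gives $h\in\psi_1\one+\cH_\ep\subset\cB^1$.

\emph{Step 4: $\xi$ is Lipschitz.} Now \eqref{lin} gives $q\in\cB^1$, and
hence $\sigma\in\cB^1$. Since $f\in\cF$, it also gives
$\omega_1,\omega_2\in\cB^1$. By Lemma \ref{lem:weight},
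$\bn^i\pa_i\tilde r$ is bounded below in a fixed neighborhood of $\Sigma$.
So $\xi_*=-\sigma\,\bn/(\bn^i\pa_i\tilde r)$ belongs to $\cB^1$. By
\eqref{sigma},
\[
\pa_i\bigl(\tilde r^\alpha(\xi-\xi_*)^i\bigr)
=-\tilde r^\alpha\pa_i\xi_*^i\in d^\alpha\cB .
\]
Lemma \ref{lem:hardy}\,(3) with $\mu=0$ and $\mu'=-1$ gives
$\bn\cdot(\xi-\xi_*)\in d\cB$. Therefore $\bn\cdot\xi\in\cB^1$, and
$\vartheta=(\xi-\xi_*)^i\pa_i\tilde r\in d\cB\subset\cB^1$. The source in
\eqref{ode} is now in $\cB^1$, and hence $\xi\in\cB^1$ on $\Omega$. We
extend $\xi$ to $\R^3$ by even reflection in $d$ and a cutoff. The
equations solved above do not involve the values of $\xi$ outside $\Omega$.
\end{proof}

\subsection{The divergence equation}
The last tool provides the artificial stress.

\begin{lem}\label{lem:div}
For $f=(f^\nu)\in\cY_0$ there are a symmetric matrix $S$ and a function
$\psi$ such that
\[
\Div S=f,\qquad \psi\in\cH_0,\qquad S+\pa_0\psi\,\one\in\cL^2,
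\]
with bounds $\prec f$. They vanish on every time interval on which $f$
vanishes.
\end{lem}

\begin{proof}
Let $\lambda^\nu=\sum_i\Gamma^\nu_{ii}$. For unknowns $\Psi^\nu$, with
$\psi=\Psi^0$, we put
\begin{gather*}
S^{00}=\ep^2\lambda^0\psi,\qquad S^{0i}=\pa_i\psi+\ep^2\lambda^i\psi,\\
S^{ij}=\pa_i\Psi^j+\pa_j\Psi^i-\delta^{ij}(\pa_k\Psi^k+\pa_0\psi).
\end{gather*}
Then
\[
\pa_\mu S^{\mu\nu}=\Delta\Psi^\nu+\ep^2\pa_0(\lambda^\nu\psi)
+\ep^2\delta^\nu_0\,\pa_i(\lambda^i\psi).
\]
The only term of $\ep^2\Gamma^\nu_{\kappa\lambda}S^{\kappa\lambda}$ with a
time derivative of $\Psi$ is $-\ep^2\lambda^\nu\pa_0\psi$. So all time
derivatives of $\Psi$ cancel, and
\[
(\Div S)^\nu=\Delta\Psi^\nu+\ep^2\Bigl((\pa_0\lambda^\nu)\psi
+\delta^\nu_0\,\pa_i(\lambda^i\psi)+\cL^2\cdot\nabla\Psi
+\cL^1\cdot\psi\Bigr).
\]
We claim that $\pa_0\lambda$ is a coefficient in $\cY_0$. By
\eqref{Yrules} this is true of $\pa_i\pa_\mu u$. It is then true of
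$\pa_0^2u$, because $\fg^{\mu\nu}\pa_\mu\pa_\nu u\in\cL^1$. The claim
follows from \eqref{Yrules}. Thus the coefficient of $\psi$ has the form
$\pa_ib^i$ with $b\in\cL^2$, and
$(\pa_ib^i)\psi=\pa_i(b^i\psi)-b^i\pa_i\psi$. For small $\ep$, Lemma
\ref{lem:ell} solves $\Div S=f$ at each time.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We put $\bar\ep=\ep$ if $\ep>0$, and $\bar\ep=1$ if $\ep=0$. Let $X_0$ be
defined on $[t_0,T]$, and fix $t_1\in(t_0,T)$.

\begin{prop}[One step of the iteration]\label{prop:step}
There are $m,c_0,C_0$ such that the following holds for small $\ep\ge0$.
Let $t_0\le s<s+3\tau\le t_1$. Let $X$ be a state on $[s,T]$ with residual
$\bR$, and assume
\begin{equation}\label{small}
\|X-X_0\|_m\le c_0,\qquad \|\bR\|_m\le c_0\tau^{C_0}.
\end{equation}
Then there is $Y\in\cX$ on $[s+3\tau,T]$ with
\[
Y\prec\bR,\qquad \bR+\mathrm d\bR(X)Y\prec\bar\ep^{-1}\|\bR\|_m\,\bR .
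\]
\end{prop}

The proof occupies the next two subsections. We call a quantity
\emph{quadratic} if it is $\prec\|\bR\|_m\bR$. The product of two
quantities which are $\prec\bR$ is quadratic.

\subsection{Construction of the correction}
There are three steps. In each of them $\chi(t)$ is a cutoff with
$|\chi^{(k)}|\le C_k\tau^{-k}$. It vanishes near the left end of the
current interval and equals one after a time $\tau$. At the end of the step
we discard this initial part of the interval.

\medskip\noindent\textbf{A.) The state is improved.}
Solve $\Box u_1=-\chi\cR$ by Lemma \ref{lem:energy}. Then $u_1\prec\bR$ in
$\cH_\ep$, and integration in time gives $\ep u_1\prec\bR$ in $\cL^2$. Let
$\hat u=u+u_1$, and mark by a hat the quantities of the state
$\hat X=(\eta,\hat u)$. Where $\chi=1$ we have
$\Box\hat u=\cT-\ep^2Q\in\cL^1$. So $\pa^2\hat u\in\cL^2$ by Lemma
\ref{lem:second}, and
\[
\hat\cR=\ep^2\pa_\mu(u_1^{\mu\nu}\pa_\nu\hat u)+\ep^2(\hat Q-Q)
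-(\hat\cT-\cT)\prec\bR\quad\text{in }\cL^1 .
\]
Thus $\hat X$ is improved, once $A_k$ is replaced by $A_k+\|u_1\|_k$. By
\eqref{small} the low norms of $u_1$ are small, and this replacement does
not change the meaning of $\prec\bR$.

By \eqref{taylor}, $\bR(\hat X)\prec\bR$. Moreover, for $Y\prec\bR$, the
expressions $\bR(\hat X)+\mathrm d\bR(\hat X)Y$ and
$\bR+\mathrm d\bR(X)(Y+(0,u_1))$ differ by a quadratic term. So we may drop
the hats and assume that $X$ is improved and that $\cR\prec\bR$ in $\cL^1$.

If $\ep=0$, we apply Proposition \ref{prop:lin} with $f=-\chi\cE$,
$F=-\chi\cR$ and $\psi=0$. By \eqref{lagr} this finishes the proof, since
$\pa_i(\xi^i\cR)$ is quadratic in $\cY_0$. From now on $\ep>0$.

\medskip\noindent\textbf{B.) The full Einstein equations are estimated.}
As $X$ is improved, $H\in\cH_\ep$, and the operator \eqref{W} has the form
$\cW H=\Box H+\ep^2\cL^2\cdot(H,\pa H)$. By \eqref{red} and
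\eqref{bianchi},
\[
\cW H=\Div\cR-\rho\,\mathsf N\cE\prec\bR\quad\text{in }\cY_\ep .
\]
The commutator $[\cW,\chi]H$ is a sum of terms $\pa_\mu(aH)$ and $\ep aH$
with $a\in\cB$, so it obeys the same bound. Lemma \ref{lem:energy} gives
$\chi H\prec\bR$ in $\cH_\ep$. Where $\chi=1$ we conclude that $\pa H$ and
$\cG=\cR-\cS H$ are $\prec\bR$ in $\cL^2$.

Next, $\cR^{0\nu}-\cC^\nu=(\cS H)^{0\nu}$ equals $\fg^{00}\pa_0H^\nu$, up
to terms in $\pa_i\cL^2+\cL^1$ which are $\prec\bR$. So $\pa_0H\prec\bR$ in
$\cY_0$ by \eqref{Yrules}. Altogether
\begin{equation}\label{Gsmall}
H,\ \pa H\prec\bR\ \text{ in }\cL^2,\qquad
\cG\prec\bR\ \text{ in $\cL^2$ and in }\cY_0 .
\end{equation}

\medskip\noindent\textbf{C.) The linearized system is solved.}
By Lemma \ref{lem:div} choose $S$ and $\psi$ with
$\Div S=\dot\chi\,\cC$. Then
\begin{equation}\label{strut}
\Div(\chi\cG-\ep S)=\chi\Div\cG .
\end{equation}
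By Proposition \ref{prop:lin} there are $\xi,h\prec\bR$ such that
\begin{equation}\label{choice}
\cR'=-\chi\cG+\ep S-\cS(\chi H),\qquad
\delta\cE+\chi\cE\ \text{ is quadratic in }\cF .
\end{equation}
We set $Y=(\xi,\,h+\xi^i\pa_iu)$. Where $\chi=1$ we have $S=0$ and
$\dot\psi_1=0$. There $h\in\cH_\ep$, and hence $Y\in\cX$ and $Y\prec\bR$.
On the whole interval we have $h\in\cB^1$ and $\pa h\in\cL^2+\cH_0$. The
divergence $\pa_\mu h^{\mu\nu}$ contains no time derivative of $\psi_1$, so
it lies in $\cL^2$.

\subsection{The error is quadratic}
We must show that $Y$ also corrects the gauge condition and the
constraints. On the whole interval of step C, put
\[
\mathsf H^\nu=\pa_\mu h^{\mu\nu}+\chi H^\nu\in\cL^2,\qquad
\cK=\cG'+\chi\cG-\ep S .
\]
Both vanish in the past. Let $\cS'H$ be the expression $\cS H$ with $\fg$
replaced by $\ep^2h$. By \eqref{Gsmall} it is quadratic in $\cL^2$. From
\eqref{red} and \eqref{choice} we obtain
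\begin{equation}\label{K}
\cK=-\cS\mathsf H-\cS'H .
\end{equation}

\emph{The divergence of $\cK$.} The variation of \eqref{bianchi} is
\[
\Div\cG'+\ep^2\Gamma'\cG
=\rho\,\delta(\mathsf N\cE)-\pa_i(\xi^i\rho\,\mathsf N\cE).
\]
We justify this separately for the two parts of $\cG$. For the Einstein
tensor $\cG+\cT$ the left side vanishes when $u$ and $h$ are smooth in $x$.
By mollification it vanishes for $u\in W^{2,\infty}$ and
$h\in W^{1,\infty}$. For the matter part, the identity
$J\Div\cT=-\rho_0\mathsf N\cE$ holds for every state. We differentiate it
and use \eqref{lagr}. Together with \eqref{strut} this gives
\[
\Div\cK=\rho\,\mathsf N(\delta\cE+\chi\cE)+\rho\,(\delta\mathsf N)\cE
-\pa_i(\xi^i\rho\,\mathsf N\cE)-\ep^2\Gamma'\cG .
\]
Every term on the right is quadratic in $\cY_0$. For the last one we use
$\Gamma'\in\cL^2+\cH_0$, both bounds for $\cG$ in \eqref{Gsmall}, and
\eqref{Yrules}.

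\emph{The gauge condition.} By \eqref{K},
$\cW\mathsf H=-\Div\cK-\Div\cS'H$, and this is quadratic in $\cY_\ep$. By
Lemma \ref{lem:energy} the equation has a solution which vanishes in the
past and is quadratic in $\cH_\ep$. It lies in $L^2$, as $\ep>0$.

This solution equals $\mathsf H$, by duality. Indeed, the adjoint of $\cW$
has the same form as $\cW$, because $\pa\Gamma\in\cL^2$. By Lemmas
\ref{lem:energy} and \ref{lem:second}, the backward adjoint problem with a
test function as source has a solution with two derivatives in $L^2$.
Pairing with it shows that an $L^2$ solution of the homogeneous equation
which vanishes in the past is zero.

So $\mathsf H$ is quadratic in $\cH_\ep$. By integration in time,
$\ep\mathsf H$ is quadratic in $\cL^2$.

\emph{The constraints.} By \eqref{K}, $\cK$ is now quadratic in $\cL^2$. By
\eqref{piola},
\[
\ep\,\pa_t(J\cK^{0\nu})=J(\Div\cK)^\nu+\dv(\cB\cdot\cK)+\cL^2\cdot\cK .
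\]
The right side is quadratic in $\cY_0$. Integrating in time, we see that
$\ep\cK^{0\nu}$ is quadratic in $\cY_0$.

\emph{Conclusion.} Where $\chi=1$, \eqref{lagr} and \eqref{choice} give
\begin{gather*}
J\cR+\delta(J\cR)=J\pa_i(\xi^i\cR),\qquad
H+\delta H=\mathsf H+\xi^i\pa_iH,\\
J\cC^\nu+\delta(J\cC^\nu)=J\cK^{0\nu}+J\pa_i(\xi^i\cC^\nu).
\end{gather*}
These three expressions and $\cE+\delta\cE$ are the components of
$\bR+\mathrm d\bR(X)Y$. Each of them is quadratic in its space, up to a
factor $\ep^{-1}$. This proves Proposition \ref{prop:step}.\qed

\subsection{Proofs of the theorems}
In the Appendix we deduce the following from Proposition \ref{prop:step}.

\begin{thm}[Approximate solutions are close to exact ones]\label{thm:shadow}
Let $X_0$ be a state on $[t_0,T]$ whose norms and bi-Lipschitz constant are
bounded by constants $M_k$. Suppose that $\|\bR(X_0)\|_k\le M_k\varrho$ for
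all $k$. If $\ep\ge0$ and $\varrho/\bar\ep$ are small enough, then there is
a state $X$ on $[t_1,T]$ with
\[
\bR(X)=0,\qquad \|X-X_0\|_k\le C_k\varrho\quad\text{for all }k.
\]
The smallness and the constants depend only on the $M_k$, the times,
$\rho_0$ and the equation of state.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta\phi^{ij}=4\pi\Pi^{ij}$, where
\[
\Pi^{ij}=\rho v^iv^j+p\,\delta^{ij}+\tfrac1{4\pi}
\bigl(\pa_i\phi\,\pa_j\phi-\tfrac12\delta^{ij}\pa_k\phi\,\pa_k\phi\bigr).
\]
By Lemma \ref{lem:ell} we have $\phi,\phi^i\in\cH_0$, hence $\Pi\in\cL^1$,
and hence $\phi^{ij}\in\cH_0$. The conservation of mass and momentum in
\eqref{EP} gives
\[
\pa_0\phi=-\ep\,\pa_i\phi^i,\qquad \pa_0\phi^i=-\ep\,\pa_j\phi^{ij}.
\]
Define $X_0=(\eta,u)$ by $u^{00}=4\phi$, $u^{0i}=4\ep\phi^i$ and
$u^{ij}=0$. The last identities show that $u$ is bounded in $\cH_\ep$, and
that
\[
H^0=0,\qquad H^i=-4\ep^2\pa_j\phi^{ij},\qquad
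\pa_0^2u^{00}=-\pa_iH^i,\qquad \pa_0^2u^{0i}=\pa_0H^i .
\]
So $H=O(\ep^2)$ in $\cL^2$. Moreover $\Delta u-\cT=O(\ep^2)$ in $\cL^1$.
Then \eqref{red} gives $\cR=O(\ep^2)$ in $\cY_\ep$, and \eqref{con} gives
$\cC=O(\ep^2)$ in $\cY_0$. By \eqref{ell}, $P$ and $\Lambda$ differ from
their Newtonian values by $O(\ep^2)$ in $\cB^1$, so $\cE=O(\ep^2)$ in
$\cF$. Theorem \ref{thm:shadow} therefore applies with $\varrho=\ep^2$ and
$t_1=0$. We obtain a state $(\eta_\ep,u_\ep)=X_0+O(\ep^2)$ with $\cR=H=0$.
Thus $\cG=0$ and the coordinates are harmonic.

The Newtonian functions $\rho^{\gamma-1}$, $u$ and $\pa u$ are Lipschitz in
$x$, the last by Lemma \ref{lem:second} with $\ep=0$. So the estimates at
equal $y$ imply the same estimates at equal $x$. This proves (1), and (2)
follows by expanding $g$ in terms of $\fg$. Since
$\Box u_\ep=\cT-\ep^2Q\in\cL^1$, Lemma \ref{lem:second} shows that
$\pa u_\ep$ is Lipschitz, and then that $u_\ep\in C^2$. The rest of (3) and
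the first part of (4) follow from \eqref{ref} and the definition of a
state.

Suppose finally that $v\to0$ at infinity for some state. As $r$ and $u$
tend to zero, so do $P$ and $\Lambda$. By interpolation their derivatives
tend to zero, and hence so does $\cE$. By Proposition \ref{prop:lin} the
correction $\xi$ tends to zero, again with its derivatives. The property
thus passes to all iterates of the Appendix and to their uniform limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:newt}]
Here $\ep=0$. We complete a flow to a state by putting $u^{00}=4\phi$.

(1) The residual of the given state $X_0$ vanishes to infinite order at
$t=0$. So $\|\bR(X_0)\|_k\le M_kT$ on $[0,T]$. We run the iteration on
$[0,T]$ with $\varrho=T$ and $\chi=1$, and we discard nothing. All
residuals and corrections vanish in the past, so no cutoff is needed. For
smoothing and interpolation we extend them by zero to $[-1,T]$. This makes
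the constants independent of $T$. For small $T$ we obtain a regular
solution which agrees with the given flow to infinite order at $t=0$.
Reversing time gives the solution on $[-T,0]$, and the two join smoothly.

(2) In $\Omega$ the equation of motion is
$\ddot\eta^i=-\pa_i(\alpha\int_0^r\mathsf p+r\mathsf p(r)+\phi)$. Suppose
that $\eta-y\in C_b^\infty$. Under either hypothesis $r$ and
$\rho=r^\alpha$ belong to $C_b^\infty(\overline\Omega)$. So does $\phi$:
Lemma \ref{lem:ell} bounds the tangential derivatives of $\phi$ and
$\nabla\phi$, and Poisson's equation then bounds the higher normal
derivatives one after another. The $j$-th time derivative of the right side
at $t=0$ depends only on $\pa_t^i\eta(0)|_\Omega$ for $i\le j$. Starting
from $\eta(0)=y$ and $\dot\eta(0)=v_0$, we thus determine all
$\pa_t^j\eta(0)$ in $C_b^\infty(\overline\Omega)$, $j\ge2$. We extend them
to $\R^3$, apply Borel's lemma, and use (1).

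(3) The state $X$ of a regular solution is improved and has zero residual.
Proposition \ref{prop:lin} and \eqref{lagr} give $Y=(\xi,w)$ with
$\mathrm d\bR(X)Y=(f,0,0,0)$. By \eqref{taylor}, the residual of $X+sY$ is
$O(s^2)$ after the force has ceased. We apply Theorem \ref{thm:shadow} with
$\varrho=s^2$.
\end{proof}

\appendix
\section{The Nash--Moser iteration on shrinking intervals}

The argument is the usual one, compare \cite{SR}. We give it in full
because the interval changes from step to step and the dependence on $\ep$
matters.

\begin{proof}[Proof of Theorem \ref{thm:shadow}]
We may assume $t_1-t_0\le1$. Put
\[
\tau_n=2^{-n-3}(t_1-t_0),\qquad s_0=t_0,\qquad s_{n+1}=s_n+4\tau_n,\qquad
\theta_{n+1}=\theta_n^{4/3}.
\]
Then $s_n\to t_1$. We take $\theta_0\ge2$ so large that
$\theta_n^{-1}\le\tau_n$ for all $n$. Let $N=6m+4$, and choose $S_\theta$
as in Proposition \ref{prop:smooth} with $l=N+9$. Suppose that $X_n$ is a
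state on $[s_n,T]$ which satisfies \eqref{small} with $\tau=\tau_n$. We
write $\bR_n=\bR(X_n)$, take $Y_n$ from Proposition \ref{prop:step}, and
define
\[
X_{n+1}=X_n+S_{\theta_n}Y_n\qquad\text{on }[s_{n+1},T].
\]
The constants below do not depend on $n$ or $\theta_0$. The factors
$C_k\tau_n^{-C_k}$ in \eqref{tame} grow exponentially in $n$. So for each
$\iota>0$ they are at most $\theta_n^\iota$, except for a number of indices
$n$ which is bounded in terms of $k$ and $\iota$.

\emph{High norms.} Let $a_n(k)=1+\varrho^{-1}\|X_n-X_0\|_k$. As long as
\eqref{small} holds, \eqref{taylor} and Proposition \ref{prop:step} give
\[
\|\bR_n\|_k\le C_k\varrho\,a_n(k+m),\qquad
\|Y_n\|_k\le C_k\tau_n^{-C_k}\varrho\,a_n(k+2m).
\]
Hence $a_{n+1}(k)\le C_k\tau_n^{-C_k}\theta_n^{2m}a_n(k)$ for $k\ge2m$.
Since $\theta_0\cdots\theta_{n-1}\le\theta_n^3$, we get
$a_n(k)\le C_k\theta_n^{6m+3}$. Therefore
\begin{equation}\label{high}
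\|\bR_n\|_k+\|Y_n\|_k\le C_k\varrho\,\theta_n^N\qquad\text{for all }k .
\end{equation}

\emph{Low norms.} We show by induction that \eqref{small} holds for all
$n$, and that
\begin{equation}\label{low}
\|\bR_n\|_0\le\varrho\,\theta_n^{-6}\qquad(n\ge1).
\end{equation}
For $n=0$ we have $\|\bR_0\|_k+\|Y_0\|_k\le C_k\varrho$. For $n\ge1$ we
interpolate between \eqref{low} and \eqref{high}, first for $\bR_n$ and
then for $Y_n$. As $N$ does not depend on $k$, this costs an arbitrarily
small power of $\theta_n$, and we obtain
\begin{equation}\label{all}
\|\bR_n\|_k+\|Y_n\|_k\le C_k\varrho\,\theta_n^{-5}\qquad\text{for all }k .
\end{equation}
It follows that $\|X_{n+1}-X_0\|_k\le C_k\varrho$. For small $\varrho$ this
gives the first condition in \eqref{small} for $X_{n+1}$.

The residual $\bR_{n+1}$ is the sum of $\bR_n+\mathrm d\bR(X_n)Y_n$, of the
Taylor remainder in \eqref{taylor}, and of
$\mathrm d\bR(X_n)(S_{\theta_n}-1)Y_n$. By Proposition \ref{prop:step},
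Proposition \ref{prop:smooth} and \eqref{high},
\[
\|\bR_{n+1}\|_0\le C\bar\ep^{-1}\theta_n
\bigl(\|\bR_n\|_m+\|Y_n\|_m\bigr)^2+C\varrho\,\theta_n^{-9}.
\]
For $n\ge1$ the right side is at most
$C(1+\varrho/\bar\ep)\varrho\,\theta_n^{-9}$. For $n=0$ it is at most
$C(\theta_0\varrho/\bar\ep+\theta_0^{-9})\varrho$. We first fix $\theta_0$
large and then take $\varrho/\bar\ep$ small. Both bounds are then at most
$\varrho\,\theta_n^{-8}=\varrho\,\theta_{n+1}^{-6}$, which is \eqref{low}
for $n+1$. The resulting bound \eqref{all} for $\bR_{n+1}$ gives the second
condition in \eqref{small}. This closes the induction.

By \eqref{all} the states $X_n$ converge on $[t_1,T]$ in all norms. Their
limit $X$ satisfies $\bR(X)=0$ and $\|X-X_0\|_k\le C_k\varrho$.
\end{proof}

\end{document}
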